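# Uniqueness beyond bounded densities for the Coulomb gradient flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the repulsive Coulomb flow in the plane is well posed for initial densities in $L^p$, for every $p$ above an absolute finite threshold. More generally, it is well posed for initial measures, possibly singular, of Frostman dimension close to 2. Uniqueness and Hölder stability hold among all nonnegative measure-valued solutions. For these data the Wasserstein gradient flow, the entropy solution and the limit of every particle approximation therefore coincide. The proof rests on a new monotonicity formula, which controls the square of the strain along trajectories. In dimensions $d\ge3$ we prove uniqueness of entropy solutions when the $L^p$ norms of the datum grow at most like $e^{c_dp}$.

## 1. Introduction

Let $\omega$ be the area of the unit sphere of $\mathbb R^d$. We study probability measures evolving by

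$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad v=K*\rho,\qquad K(x)=\frac{x}{\omega|x|^d}.\tag{1.1}$$

This is the Wasserstein gradient flow of the Coulomb energy. For $d=2$ it is the Chapman–Rubinstein–Schatzman–E model for vortices of one sign.

For $d=1$, Bonaschi, Carrillo, Di Francesco and Peletier [BCDP] proved that the gradient flow, the entropy solution and the particle limit coincide for measure data. Their entropy condition is Oleinik's inequality, which for the density reads $\rho_t\le C/t$. They use geodesic convexity and a reduction to Burgers' equation. Both tools are lost when $d\ge2$.

### Previous results for $d\ge2$

* **Existence.** Every measure datum has a solution with $\rho_t\le1/t$; see Lin–Zhang [LZ] and Serfaty–Vázquez [SV]. Planar gradient flows were constructed in [AS, AMS].
* **Uniqueness.** Bounded solutions are unique [LZ, AS, BLL, SV]. Arguments in the style of Yudovich [Y] extend this to borderline classes, such as BMO or $\|\rho\|_{L^p}\lesssim\log p$; see [AB, IS]. In these classes the velocity is still almost Lipschitz. Serfaty and Vázquez list "obtaining uniqueness results beyond the class of bounded solutions" first among the main open problems. To our knowledge, uniqueness for general $L^p$ data was not known for any finite $p$.
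* **Particles.** The mean-field limit is known for regular solutions [D, Se, NS] and, recently, for bounded ones [JQWZ]. The convergence exponent in [JQWZ] decays in time like $(1+t\|\rho_0\|_\infty)^{-c}$.

### Results

Following Delort and Schochet [Sc], set

$$Q_\varphi(\mu,\nu)=\frac12\iint_{x\ne y}(\nabla\varphi(x)-\nabla\varphi(y))\cdot K(x-y)\,d\mu(x)\,d\nu(y).$$

A *weak solution* is a narrowly continuous curve $(\nu_t)_{t\ge0}$ of probability measures such that

$$\langle\nu_t-\nu_0,\varphi\rangle=\int_0^tQ_\varphi(\nu_\tau,\nu_\tau)\,d\tau\qquad\text{for all }\varphi\in C_c^\infty,\ t\ge0 .$$

An *entropy solution* is a weak solution with density $\nu_t\le1/t$ for all $t>0$. For $d=2$ the kernel of $Q_\varphi$ is bounded, so weak solutions may be arbitrarily singular. For $d\ge3$ we consider only entropy solutions.

We use the distance

$$\operatorname{dist}(\mu,\nu)=\sup\{\langle\mu-\nu,\psi\rangle:\ \psi\text{ is 1-Lipschitz and supported in a ball of radius }1\}.$$

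It metrizes narrow convergence of probability measures, and $\operatorname{dist}\le\min(2,W_1)$. Finally, put

$$[\mu]_\alpha=\sup_{x,r}\ r^{\alpha-d}\mu(B(x,r)).$$

**Theorem 1.** *Let $d=2$. There are absolute constants $\alpha\in(0,\frac12]$ and $C$ with the following property. Let $\mu$ be a probability measure with $[\mu]_\alpha\le A$, where $A\ge1$. Then there is exactly one weak solution $\rho$ with $\rho_0=\mu$. It is an entropy solution, and $[\rho_t]_\alpha\le CA$ for all $t$. Every weak solution $\nu$ satisfies*

$$\operatorname{dist}(\nu_t,\rho_t)\le C\big(A(1+t)\big)^C\operatorname{dist}(\nu_0,\mu)^{1/12}\qquad(t\ge0).\tag{1.2}$$

*In particular, this holds for every probability density in $L^p(\mathbb R^2)$ with $p\ge p_0:=2/\alpha$.*

The theorem also covers singular data, such as the natural measures on self-similar Cantor sets of dimension close to 2. It contrasts with the planar Euler equation, which is (1.1) with $v$ rotated by a right angle. For that equation, with no sign condition on the vorticity, recent preprints construct non-unique solutions whose vorticity lies in every $L^p$, $p<\infty$ [Ch, Co].

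Theorem 1 gives planar versions of the equivalence theorem and the particle theorem of [BCDP].

**Corollary 2.** *Let $\mu$ and $\rho$ be as in Theorem 1.*

*(a) Let $\nu^n_t$ be the empirical measure of the system $\dot x_i=\frac1n\sum_{j\ne i}K(x_i-x_j)$, started from any $n$ distinct points. Then (1.2) holds for $\nu^n$. Thus $\nu^n_0\rightharpoonup\mu$ implies $\nu^n_t\rightharpoonup\rho_t$, locally uniformly in time, with no assumption on energy or separation.*

*(b) If $\mu$ has finite second moment, then $\rho$ is the unique Wasserstein gradient flow of $\mathcal W(\nu)=-\frac1{4\pi}\iint\log|x-y|\,d\nu\,d\nu$ starting from $\mu$.*

**Theorem 3.** *For each $d\ge3$ there is $c_d>0$ such that every probability density $\mu$ with*

$$\liminf_{p\to\infty}\ \tfrac1p\log\|\mu\|_{L^p}<c_d$$

*is the initial datum of exactly one entropy solution.*

**Scope.** The constant $\alpha$ is effective but small, and we have not computed it. Some restriction is necessary, because Theorem 1 is false for $\alpha=1$. Indeed, the semicircle laws of variance $1+t/2\pi$ on a line form a weak solution (Dyson's flow). Their datum has $[\mu]_1<\infty$, and it also generates an absolutely continuous entropy solution. We do not settle uniqueness of entropy solutions for all measures, or for $L^p$ data when $d\ge3$.

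### The monotonicity formula

Call $\rho$ *regular* if it is the classical solution whose datum is a probability density in $C_c^\infty$. A *trajectory* is a solution of $\dot X_t=v_t(X_t)$. Define

$$N(t,x,r)=\frac t\omega\int\frac{\rho_t(y)\,dy}{\max(|x-y|,r)^d},\qquad S(t,x,r)=\int_{|x-y|>r}\nabla K(x-y)\rho_t(y)\,dy .$$

The matrix $S$ is the strain at scale $r$, and $|S|$ denotes its Frobenius norm.

**Theorem 4.** *There are constants $\gamma_d\ge0$, with $\gamma_2=0$, such that for every regular solution, every trajectory and all $r,t>0$,*

$$t\frac{d}{dt}N(t,X_t,r)\ \ge\ \frac12\,|tS(t,X_t,r)|^2-2d-\gamma_dN(t,X_t,r).$$

The bound $\rho_t\le1/t$ alone gives only $|tS|\lesssim\log(1/r)$. Between times $s$ and $t$, this allows an error $\epsilon$ to grow to $\epsilon^{(s/t)^C}$. That is why the classical argument needs nearly bounded data.

Theorem 4 shows that large strain forces $N$ to increase. We measure the difference of two solutions against a weight $e^{\kappa N}$, which absorbs the strain. In the plane, errors then grow only by a factor $(t/s)^\Lambda$, with $\Lambda$ absolute. On the other hand, two solutions with the same datum differ appreciably at time $s$ only at scales $\lesssim s^{1/\alpha}$. For small $\alpha$, this beats the growth as $s\to0$.

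Comparing solutions through their mollifications at many scales is also the approach of Nguyen and Serfaty [NS], for smooth limits. The new ingredients here are Theorem 4 and the weight.

## 2. Preliminaries

Constants $C$ depend only on $d$ unless indicated. We write $B_R=B(0,R)$. Fix a radial $\phi\in C_c^\infty(B_1)$ with $\phi\ge0$, $\int\phi=1$ and $\phi>0$ on $\overline B_{1/2}$. Put $\phi_r=r^{-d}\phi(\cdot/r)$. Fix also a radial $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$.

We use the classical theory of (1.1) [BLL, LZ]. Regular solutions are global and have compact support at each time. Their velocity is bounded and generates a flow of homeomorphisms $X_t$, with

$$\rho_t=(X_t)_\#\rho_0,\qquad \rho_t(X_t(x))=\frac{\rho_0(x)}{1+t\rho_0(x)} .$$

Hence $\rho_t\le1/t$ and $\|\rho_t\|_{L^p}\le\|\rho_0\|_{L^p}$.

If $0\le g\le D$ and $0\le a<d$, rearrangement gives

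$$\int|x-y|^{-a}g(y)\,dy\le C_aD^{a/d}\|g\|_{L^1}^{1-a/d}.\tag{2.1}$$

Thus entropy solutions satisfy

$$|K*\nu_t|\le Ct^{1/d-1},\qquad|Q_\varphi(\nu_t,\nu_t)|\le C\|D^2\varphi\|_\infty\,t^{2/d-1}.\tag{2.2}$$

For $d=2$ the second bound holds for every weak solution. We call $\nu$ *admissible* if it is a weak solution and $d=2$, or an entropy solution and $d\ge3$.

**Approximation.** Given a probability measure $\mu$, let $\mu^n$ be $(\mu|_{B_n})*\phi_{1/n}$ normalized to mass one. Let $\rho^n$ be the regular solution with datum $\mu^n$. By (2.2), these curves are tight and equicontinuous on bounded time intervals. A subsequence therefore converges narrowly, at every time, to a continuous curve $\rho$ with $\rho_0=\mu$ and $\rho_t\le1/t$.

For $t>0$, the region $|x-y|<\eta$ contributes $O(\eta^2/t)$ to $Q_\varphi(\rho_t^n,\rho_t^n)$, uniformly in $n$. So $Q_\varphi$ passes to the limit. By (2.2) and dominated convergence, $\rho$ is an entropy solution.

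**Frostman bounds.** For $0<\alpha\le\frac12$, summing over dyadic annuli gives

$$\frac1r\int_{|x-y|\le r}\frac{d\mu(y)}{|x-y|^{d-1}}+\int_{|x-y|>r}\frac{d\mu(y)}{|x-y|^{d}}\le\frac C\alpha[\mu]_\alpha\,r^{-\alpha}.\tag{2.3}$$

Taking $r$ comparable to $|x-x'|$, we obtain

$$|K*\mu(x)-K*\mu(x')|\le C_\alpha[\mu]_\alpha|x-x'|^{1-\alpha}.\tag{2.4}$$

**Lemma 2.1.** *For $0<\alpha\le\frac12$, regular solutions satisfy $[\rho_t]_\alpha\le C_\alpha[\rho_0]_\alpha$ for all $t$.*

*Proof.* The number $A^*=\sup_t[\rho_t]_\alpha$ is finite, because $\rho$ is bounded and has mass one. Let $B$ be a ball of radius $r$.

If $A^*t\ge2|B_1|r^\alpha$, then $\rho_t(B)\le|B_1|r^d/t\le\frac12A^*r^{d-\alpha}$.

Suppose instead that $A^*t<2|B_1|r^\alpha$. By (2.4), any two trajectories satisfy $\big|\frac d{dt}|X_t-Y_t|^\alpha\big|\le C_\alpha A^*$. So $X_t^{-1}(B)$ has diameter at most $C_\alpha r$, and $\rho_t(B)\le C_\alpha[\rho_0]_\alpha r^{d-\alpha}$.

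Therefore $A^*\le\max(\frac12A^*,C_\alpha[\rho_0]_\alpha)$. ∎

## 3. Proof of the monotonicity formula

To obtain $\gamma_2=0$, we need the next two inequalities with their exact constants.

**Lemma 3.1.** *For measurable $F:(0,\pi)\to[0,1]$,*

$$\int_0^\pi\!\!\int_0^\pi\sin(2|\xi-\eta|)F(\xi)F(\eta)\,d\xi\,d\eta\le2\int_0^\pi F(\xi)\sin^2\xi\,d\xi .$$

*Proof.* Let $I$ be the symmetric bilinear form with kernel $\sin(2|\xi-\eta|)$. Since $\int_0^\pi\sin(2|\xi-\eta|)\,d\eta=2\sin^2\xi$, the right side equals $I(F,1)$, and $I(1,1)=\pi$. With $g=2F-1$,

$$I(F,1)-I(F,F)=\tfrac14\big(\pi-I(g,g)\big).$$

It suffices to show that $I(g,g)\le\pi$ whenever $|g|\le1$.

The kernel is continuous, so by weak-$*$ compactness $I(g,g)$ attains its maximum on $\{|g|\le1\}$. Let $g$ be a maximizer, and put

$$U(\xi)=\int_0^\pi\sin(2|\xi-\eta|)g(\eta)\,d\eta .$$

Varying $g$ toward $\operatorname{sign}U$ shows that $g=\operatorname{sign}U$ a.e. on $\{U\ne0\}$. Hence $I(g,g)=\int_0^\pi|U|$. Direct computation gives

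$$U''+4U=4g,\qquad U(\pi)=-U(0),\qquad U'(\pi)=-U'(0).$$

So $U$ extends to a $C^1$ function on $\mathbb R$ with $U(\xi+\pi)=-U(\xi)$. The extension satisfies $U''+4U=4\operatorname{sign}U$ on $\{U\ne0\}$.

We may assume $U\not\equiv0$. By antiperiodicity, the components of $\{U\neq0\}$ are bounded. On a component $(a,a+L)$, solving the equation gives

$$|U(a+\tau)|=2\sin\tau\,(\sin\tau+b\cos\tau),\qquad b=\tfrac12|U'(a)|\ge0 .$$

In particular, every component has length greater than $\pi/2$.

Suppose $b>0$. Then $L<\pi$ and $U'(a+L)\ne0$, so another component begins at $a+L$. Both components are longer than $\pi/2$, so the second contains $a+\pi$. This contradicts $U(a+\pi)=-U(a)=0$.

Hence $b=0$ and $L=\pi$. Since $|U|$ is $\pi$-periodic, $I(g,g)=\int_0^\pi2\sin^2\tau\,d\tau=\pi$. ∎

**Lemma 3.2.** *Let $f:\mathbb R^2\to[0,1]$ satisfy $\int f|y|^{-2}dy<\infty$. Let $\vartheta\in[0,\pi]$ be the angle between $y$ and $z$. Then*

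$$\iint\frac{\sin^2\vartheta\,\cos\vartheta}{|y|\,|z|\,|y-z|^2}\,f(y)f(z)\,dy\,dz\le\frac\pi2\int\frac{f(y)}{|y|^2}\,dy .$$

*Proof.* Identify $\mathbb R^2$ with $\mathbb C$. Each line that misses the origin is uniquely of the form $\{e^{i\beta}(\tau+i\lambda):\tau\in\mathbb R\}$, with $\lambda>0$ and $\beta\in[0,2\pi)$. Describe a pair $(y,z)$ by the line through it and by its coordinates $\tau,\tau'$ on that line. The Blaschke–Petkantschin formula [Sa] gives

$$dy\,dz=|y-z|\,d\tau\,d\tau'\,d\lambda\,d\beta .$$

Substitute $\tau=\lambda\cot\xi$ and $\tau'=\lambda\cot\eta$, with $\xi,\eta\in(0,\pi)$. Then

$$y=\frac{\lambda e^{i(\beta+\xi)}}{\sin\xi},\qquad|d\tau|=\frac{|y|^2}{\lambda}d\xi,\qquad\vartheta=|\xi-\eta|,\qquad|y||z|\sin\vartheta=\lambda|y-z| .$$

The last identity computes the area of the triangle $0yz$ in two ways. Put $F_{\lambda,\beta}(\xi)=f(\lambda e^{i(\beta+\xi)}/\sin\xi)$. The left side of the lemma becomes

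$$\frac12\iint\left[\int_0^\pi\!\!\int_0^\pi\sin(2|\xi-\eta|)F_{\lambda,\beta}(\xi)F_{\lambda,\beta}(\eta)\,d\xi\,d\eta\right]\frac{d\lambda}\lambda\,d\beta .$$

For each fixed $\xi$, polar coordinates give

$$\iint F_{\lambda,\beta}(\xi)\,\frac{d\lambda}\lambda\,d\beta=\int\frac{f(y)}{|y|^2}\,dy .$$

In particular, all the integrals converge absolutely. Now apply Lemma 3.1 on each line and use $\int_0^\pi\sin^2\xi\,d\xi=\pi/2$. ∎

**Proof of Theorem 4.** Put $W(y)=\max(|y|,1)^{-d}$, $f(y)=t\rho_t(X_t+ry)$ and $u=K*f$. Then $0\le f\le1$ and $N=\frac1\omega\int Wf$. The function $W$ is Lipschitz and $\rho_t$ does not charge spheres, so we may differentiate along the flow:

$$t\dot N=N+\frac1\omega\int\nabla W(y)\cdot\big(u(y)-u(0)\big)f(y)\,dy .$$

Write $f=f_0+f_1$ with $f_0=f\mathbf 1_{B_1}$. We have $|K*f_0|\le\int_{B_1}|K|=1$ and $\frac1\omega\int|\nabla W|=d$. Hence

$$t\dot N\ge N-2d+\iint k(y,z)f_1(y)f_1(z)\,dy\,dz,\qquad k(y,z)=-\frac d\omega\,\frac{y\cdot(K(y-z)+K(z))}{|y|^{d+2}} .\tag{3.1}$$

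Moreover $tS=\int\nabla K(y)f_1(y)\,dy$, where $\nabla K(y)=\dfrac{1}{\omega|y|^d}\Big(\mathrm{Id}-d\,\dfrac{y\otimes y}{|y|^2}\Big)$.

*The case $d=2$.* Put $a=|y|$ and $b=|z|$. Then

$$k(y,z)=\frac{b^2\cos2\vartheta-ab\cos\vartheta}{2\pi^2a^2b^2|y-z|^2},\qquad\nabla K(y):\nabla K(z)=\frac{\cos2\vartheta}{2\pi^2a^2b^2}.$$

Using $a^2+b^2=|y-z|^2+2ab\cos\vartheta$, we find

$$\frac{k(y,z)+k(z,y)}2=\frac12\nabla K(y):\nabla K(z)-\frac1{\pi^2}\,\frac{\sin^2\vartheta\cos\vartheta}{ab\,|y-z|^2}.$$

By Lemma 3.2,

$$\iint kf_1f_1\ge\frac12|tS|^2-\frac1{2\pi}\int\frac{f_1}{|y|^2}\ge\frac12|tS|^2-N .$$

The term $-N$ cancels the term $N$ in (3.1). This proves the theorem with $\gamma_2=0$.

*The case $d\ge3$.* Since $\nabla K(z)$ is traceless,

$$\nabla K(y):\nabla K(z)=-\frac d\omega\,\frac{y\cdot\nabla K(z)y}{|y|^{d+2}} .$$

Define $e(y,z)=k(y,z)-\mathbf 1_{|y|<|z|}\,\nabla K(y):\nabla K(z)$. For $|z|\ge2|y|$, Taylor expansion of $K$ at $-z$ gives $|e|\le C|y|^{1-d}|z|^{-d-1}$. For $|z|<2|y|$, we have

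$$|e|\le C|y|^{-d-1}\big(|y-z|^{1-d}+|z|^{1-d}\big).$$

Thus $\int|e(y,z)|\,dz\le C|y|^{-d}$. By symmetry of the main term, $\iint kf_1f_1\ge\frac12|tS|^2-CN$. Insert this in (3.1). ∎

## 4. An estimate at a fixed time

A *gauge* is a positive function $\Theta(x,r)$ on $\mathbb R^d\times(0,\infty)$ such that, for $r\le R$ and all $x,y$,

$$\Big(\frac Rr\Big)^{3/2}\le\frac{\Theta(x,r)}{\Theta(x,R)}\le\Big(\frac Rr\Big)^{7/4},\qquad\Theta(x,r)\le e^{|x-y|/r}\,\Theta(y,r).$$

What matters is that both exponents lie strictly between 1 and 2. Two finite nonnegative measures $f,g$ are *$\Theta$-close* if

$$f*\phi_r(x)\le1\quad\text{and}\quad|(g-f)*\phi_r(x)|\le2\Theta(x,r)\qquad\text{whenever }\Theta(x,r)\le1 .$$

This notion is invariant under replacing $f,g,\Theta$ by $f(x_0+R\,\cdot)$, $g(x_0+R\,\cdot)$ and $\Theta(x_0+R\,\cdot,R\,\cdot)$. Here measures are rescaled as densities.

Throughout this section, $f$ and $g$ are $\Theta$-close and $\theta:=\Theta(0,1)\le1$. Put $\sigma=g-f$ and $m=f+g$. A *dyadic* number is an integer power of 2. Let $h$ be the largest dyadic number with $h\le\theta^{4/7}$.

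We first record that

$$m(B_R)\le CR^d\qquad(R\ge1),\tag{4.1}$$

$$m(B(x,\ell))\le C\ell^d,\qquad|\sigma*\phi_\ell(x)|\le C\theta\ell^{-7/4}\qquad(|x|\le10,\ h\le\ell\le1).\tag{4.2}$$

Indeed, if $\Theta(x,r)\le1$, then $m*\phi_r(x)\le4$, so $m(B(x,r/2))\le Cr^d$. This gives (4.1). In the range of (4.2),

$$\Theta(x,\ell)\le e^{10}\theta\ell^{-7/4}\le L:=4e^{10}.$$

So $\Theta(x,2L\ell)\le1$, which gives the first bound in (4.2). The second bound follows from closeness if $\Theta(x,\ell)\le1$, and from the first bound otherwise.

**Lemma 4.1.** *Let $\ell\in[h,1]$ be dyadic. Let $\psi\in C^2$ be supported in $\overline B_2$, with $|\psi|+\ell^2|D^2\psi|\le1$. Then $|\langle\sigma,\psi\rangle|\le C\theta\ell^{-7/4}$.*

*Proof.* Summing over dyadic $r$, write

$$\psi=\psi*\phi_\ell*\phi_\ell+\sum_{h<r\le\ell}\psi*(\phi_{r/2}-\phi_r)*(\phi_{r/2}+\phi_r)+(\psi-\psi*\phi_h*\phi_h).$$

All terms are supported in $\overline B_4$. Since $\phi$ is even, $\|\psi-\psi*\phi_r\|_\infty\le C(r/\ell)^2$. In the first term and in the sum, move the last convolution onto $\sigma$ and use (4.2). For the remainder use (4.1). This gives

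$$|\langle\sigma,\psi\rangle|\le C\theta\ell^{-7/4}+C\sum_{r\le\ell}(r/\ell)^2\,\theta r^{-7/4}+C(h/\ell)^2 .$$

The sum is at most $C\theta\ell^{-7/4}$, and $(h/\ell)^2\le(h/\ell)^{7/4}\le\theta\ell^{-7/4}$. ∎

**Proposition 4.2.** *Assume also that $f$ has a bounded density. If $d=2$, put $E=1$. If $d\ge3$, assume that $f$ and $g$ have densities at most $D$, and put $E=D^{1-2/d}$. Let*

$$V=K*f(0),\qquad G_f=\Big|\int_{|y|>1}\nabla K\,df\Big|+\int_{B_1}|K|\,df .$$

*Then*

$$\big|Q_\phi(g,g)-Q_\phi(f,f)-\langle\sigma,V\cdot\nabla\phi\rangle\big|\le C_*\theta\,(1+E+G_f),$$

*where $C_*$ depends only on $d$.*

*Proof.* By symmetry, $Q_\phi(g,g)-Q_\phi(f,f)=Q_\phi(\sigma,m)$. For dyadic $\ell$ put $K_\ell=(\chi(\cdot/\ell)-\chi(2\,\cdot/\ell))K$. Split $K$ into odd kernels:

$$K=\chi(\cdot/h)K+\sum_{h<\ell\le1}K_\ell+K^{\rm far},\qquad K^{\rm far}=(1-\chi)K=\sum_{\ell\ge2}K_\ell .$$

We estimate the corresponding parts of $Q_\phi(\sigma,m)$.

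*Scales below $h$.* This part is bounded in absolute value by

$$C\int_{B_2}\int_{0<|x-y|<h}|x-y|^{2-d}\,dm(y)\,dm(x)\le CEh^2\le CE\theta .$$

We used (4.1), (4.2) and, for $d\ge3$, (2.1).

*Scales $h<\ell\le1$.* The contribution of $K_\ell$ is $\langle\sigma,\psi_\ell\rangle$, where

$$\psi_\ell(x)=\frac12\int(\nabla\phi(x)-\nabla\phi(y))\cdot K_\ell(x-y)\,dm(y).$$

The function $\psi_\ell$ is supported in $\overline B_2$. For $j\le2$, the $j$-th derivative in $x$ of the integrand is $O(\ell^{2-d-j})$, and it vanishes unless $|x-y|<\ell$. So (4.2) gives $|\psi_\ell|+\ell^2|D^2\psi_\ell|\le C\ell^2$. By Lemma 4.1, $|\langle\sigma,\psi_\ell\rangle|\le C\theta\ell^{1/4}$. These terms sum to at most $C\theta$.

*Scales above 1.* Put $u=K^{\rm far}*f$. The contribution of $K^{\rm far}$, minus $\langle\sigma,V\cdot\nabla\phi\rangle$, equals

$$\langle g,\nabla\phi\cdot(K^{\rm far}*\sigma)\rangle+\langle\sigma,\nabla\phi\cdot(u-V)\rangle .\tag{4.3}$$

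Let $|x|\le1$ and $\ell\ge2$. Rescale by $\ell$ and apply Lemma 4.1, at unit scale, to the components of $y\mapsto K_1(x/\ell-y)$. We obtain

$$|K_\ell*\sigma(x)|\le C\ell\,\Theta(0,\ell)\le C\theta\ell^{-1/2}.$$

After summing over $\ell$, the first term of (4.3) is at most $C\theta$ in absolute value.

Next, $|u(0)-V|\le G_f$. By (4.1), we also have $|\nabla u(0)|\le G_f+C$ and

$$|D^2u|\le C\int(1+|y|)^{-d-1}df(y)\le C\quad\text{on }B_1 .$$

Thus $\|\nabla\phi\cdot(u-V)\|_{C^2}\le C(1+G_f)$. Lemma 4.1 bounds the second term of (4.3) by $C\theta(1+G_f)$. ∎

## 5. A comparison principle

From now on, $\rho$ is a regular solution, $\nu$ is an admissible solution, and $\sigma_t=\nu_t-\rho_t$. Trajectories are those of $\rho$. Put

$$G(t,x,r)=|S(t,x,r)|+\frac1r\int_{B(x,r)}|K(x-y)|\rho_t(y)\,dy .$$

**Proposition 5.1.** *Let $J=[t_0,t_1]\subset[0,\infty)$ and $\varepsilon>0$. Let $M:J\to(0,\infty)$ be $C^1$ and nonincreasing. Let $\Theta_t$, $t\in J$, be gauges with $\Theta_t(x,r)\ge(\varepsilon/r)^{3/2}$. Assume that for every $r\ge\varepsilon$:*

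*(i) $\rho_t*\phi_r\le M(t)$ for $t\in J$;*

*(ii) along every trajectory, $\Theta_t(X_t,r)$ is absolutely continuous, and for a.e. $t\in J$*

$$\frac d{dt}\log\big(M\Theta_t(X_t,r)\big)\ge C_*\big(M+M^{2/d}t^{2/d-1}+G(t,X_t,r)\big).$$

*If the bound*

$$|\sigma_t*\phi_r(x)|\le M(t)\Theta_t(x,r)\qquad\text{whenever }\Theta_t(x,r)\le1\tag{5.1}$$

*holds at $t=t_0$, then it holds for all $t\in J$.*

*Proof.* Only radii $r\ge\varepsilon$ occur in (5.1). Fix such a radius and a trajectory, and set

$$a(t)=\sigma_t*\phi_r(X_t),\qquad b(t)=M(t)\Theta_t(X_t,r).$$

By (ii), both $b(t)$ and $\Theta_t(X_t,r)$ are nondecreasing. So if $\Theta_t(X_t,r)\le1$ at some time, the same holds at all earlier times in $J$. With $\varphi=\phi_r(\cdot-X_t)$, the weak formulation gives, for a.e. $t$,

$$\dot a=Q_\varphi(\nu_t,\nu_t)-Q_\varphi(\rho_t,\rho_t)-\langle\sigma_t,v_t(X_t)\cdot\nabla\varphi\rangle .$$

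By (2.2), $|\dot a|\le C_\varepsilon r^{-3/2}(t^{2/d-1}+t^{1/d-1})$. Also $b\ge M(t_1)(\varepsilon/r)^{3/2}$. Hence there is $\tau>0$, independent of $r$ and of the trajectory, such that $|a(t)-a(t')|\le b(t)$ for all $t,t'\in J$ with $|t-t'|\le\tau$.

Suppose that (5.1) holds at time $t'$, and let $J'=J\cap[t',t'+\tau]$. By the preceding remarks, (5.1) holds on $J'$ with an extra factor 2. Together with (i), this says that $\rho_t/M$ and $\nu_t/M$ are $\Theta_t$-close for $t\in J'$.

At times $t\in J'$ with $\Theta_t(X_t,r)\le1$, apply Proposition 4.2 to

$$f=M^{-1}\rho_t(X_t+r\,\cdot),\qquad g=M^{-1}\nu_t(X_t+r\,\cdot).$$

Here $\theta=\Theta_t(X_t,r)$, $E=(Mt)^{2/d-1}$ and $G_f=G/M$. By scaling,

$$|\dot a|=M^2\big|Q_\phi(g,g)-Q_\phi(f,f)-\langle g-f,V\cdot\nabla\phi\rangle\big|\le C_*\big(M+M^{2/d}t^{2/d-1}+G\big)\,b\le\dot b .$$

Integrating from $t'$ gives (5.1) on $J'$, without the factor 2. Finitely many such steps cover $J$. ∎

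We shall convert closeness into a bound on the distance. If $\rho_t/M$ and $\nu_t/M$ are $\Theta$-close, then

$$\operatorname{dist}(\nu_t,\rho_t)^2\le C\eta,\qquad\eta:=(1+M)\sup_x\Theta(x,1).\tag{5.2}$$

This is trivial if $\eta\ge1$. If $\eta<1$, Lemma 4.1 gives $|\langle\sigma_t,\psi\rangle|\le C\eta\|\psi\|_{C^2}$ for $\psi$ supported in any ball of radius 2. Mollifying a Lipschitz test function at scale $\ell\le1$ then gives $\operatorname{dist}(\nu_t,\rho_t)\le2\ell+C\eta/\ell$. Take $\ell=\sqrt\eta$.

## 6. Proof of Theorems 1 and 3

Since $\rho_t\le1/t$ and $\rho_t$ has mass one,

$$-1\le r\,\partial_rN\le0,\qquad|\nabla_xN|\le\frac dr,\qquad0\le N\le C+\log_+\frac{t^{1/d}}r .\tag{6.1}$$

**Proposition 6.1.** *Let $0<\alpha\le\frac12$, $0<\varepsilon\le1$, $0<\kappa\le\frac1{2d}$ and $A,T\ge1$. Suppose that $[\rho_t]_\alpha\le A$ for all $t$, that $\operatorname{dist}(\nu_0,\rho_0)\le\varepsilon^{3d}$, and that*

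$$\Lambda\ge1+3C_*+\frac{C_*^2}{2\kappa}+\kappa\Big(2d+\gamma_d\sup_{t\le T,\ x,\ r\ge\varepsilon}N(t,x,r)\Big).\tag{6.2}$$

*Then, with $C,C_0,C_1$ depending only on $d$,*

$$\sup_{t\le T}\operatorname{dist}(\nu_t,\rho_t)^2\le Ce^{C_1/\alpha}\,\varepsilon^{3/2}\,\big(C_0AT\varepsilon^{-\alpha}\big)^{\Lambda+1}.\tag{6.3}$$

*Proof.* **Step 1: the initial layer.** For $\varepsilon\le r\le1$ we have $|\sigma_0*\phi_r|\le C\varepsilon^{3d}r^{-d-1}$. For $r\ge1$, a partition of unity and the bound on the total mass give $|\sigma_0*\phi_r|\le C\min(\varepsilon^6,r^{-2})$. Hence, for some $C_0\ge\max(1,\|\phi\|_\infty)$,

$$|\sigma_0*\phi_r|\le C_0(\varepsilon/r)^{3/2}\qquad(r\ge\varepsilon).$$

Put $M=C_0A\varepsilon^{-\alpha}$ and $s=1/M\le1$. For $r\ge\varepsilon$ we have $\rho_t*\phi_r\le M$, and (2.3) gives $G\le CM/\alpha$. So Proposition 5.1 applies on $[0,s]$ with this constant $M$ and

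$$\Theta_t(x,r)=e^{\lambda(t)}(\varepsilon/r)^{3/2},\qquad\lambda(t)=C_*\int_0^t\Big(M+M^{2/d}\tau^{2/d-1}+\frac{CM}\alpha\Big)d\tau .$$

We have $\lambda(s)\le C_1/\alpha$. Put $\delta=e^{C_1/\alpha}\varepsilon^{3/2}$. Then

$$|\sigma_s*\phi_r|\le s^{-1}\delta r^{-3/2}\qquad\text{whenever }\delta r^{-3/2}\le1 .\tag{6.4}$$

Moreover, (5.2) gives $\operatorname{dist}(\nu_t,\rho_t)^2\le C\delta/s$ for $t\le s$.

**Step 2: polynomial growth.** On $[s,T]$ take instead

$$M(t)=\frac1t,\qquad\Theta_t(x,r)=\delta\Big(\frac ts\Big)^{\Lambda}r^{-3/2}\,e^{\kappa N(t,x,r)} .$$

By (6.1) and $\kappa\le\frac1{2d}\le\frac14$, each $\Theta_t$ is a gauge, and $\Theta_t\ge(\varepsilon/r)^{3/2}$. Condition (i) of Proposition 5.1 holds because $\rho_t\le1/t$. The bound (5.1) holds at time $s$ by (6.4).

Since $G\le|S|+1/t$, condition (ii) follows from

$$\Lambda-1+\kappa\,t\dot N\ge C_*(3+|tS|).$$

This inequality is a consequence of Theorem 4, (6.2) and

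$$C_*|tS|\le\frac\kappa2|tS|^2+\frac{C_*^2}{2\kappa}.$$

So (5.1) holds on $[s,T]$. By (6.1), $e^{\kappa N(t,x,1)}\le CT$. Now (5.2) gives $\operatorname{dist}(\nu_t,\rho_t)^2\le C\delta(T/s)^{\Lambda+1}$ on $[s,T]$. Together with Step 1, this is (6.3). ∎

**Proof of Theorem 1.** Take $\kappa=\frac14$. Since $\gamma_2=0$, condition (6.2) holds with the absolute constant $\Lambda=2+3C_*+2C_*^2$. This constant does not depend on $\alpha$, so we may define

$$\alpha=\frac1{2(\Lambda+1)} .$$

Let $\mu^n$, $\rho^n$ and the entropy solution $\rho$ be as in Section 2. For large $n$ we have $[\mu^n]_\alpha\le2A$. Lemma 2.1 gives $[\rho^n_t]_\alpha\le CA$, and this bound passes to $\rho$.

Let $\nu$ be any weak solution. Whenever $0<\varepsilon\le1$ and $\operatorname{dist}(\nu_0,\mu^n)\le\varepsilon^6$, estimate (6.3) gives

$$\sup_{t\le T}\operatorname{dist}(\nu_t,\rho^n_t)^2\le C(AT)^{\Lambda+1}\varepsilon .$$

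Optimizing in $\varepsilon$, we get

$$\sup_{t\le T}\operatorname{dist}(\nu_t,\rho^n_t)\le C(AT)^{(\Lambda+1)/2}\operatorname{dist}(\nu_0,\mu^n)^{1/12}.$$

This inequality also holds, trivially, if $\operatorname{dist}(\nu_0,\mu^n)>1$. Letting $n\to\infty$ along the subsequence proves (1.2), and (1.2) implies uniqueness. Finally, Hölder's inequality shows that $[\mu]_\alpha<\infty$ for every probability density in $L^p$ with $p\ge2/\alpha$. ∎

**Proof of Theorem 3.** Existence was shown in Section 2. Let $\nu$ be an entropy solution with datum $\mu$, and fix $T\ge1$. Let $\beta>0$ and $c_d>0$ be constants to be chosen below. By hypothesis, there are arbitrarily large $p$ with $\|\mu\|_{L^p}\le e^{c_dp}$. For such $p$ set

$$\alpha=d/p,\qquad q=\beta p,\qquad\varepsilon=e^{-q^2},\qquad\kappa=1/q .$$

For large $n$, we have $\operatorname{dist}(\mu,\mu^n)\le\varepsilon^{3d}$ and $\|\rho^n_t\|_{L^p}\le2e^{c_dp}$. By Hölder's inequality, $[\rho^n_t]_\alpha\le A:=Ce^{c_dp}$.

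For large $p$, (6.1) bounds the supremum in (6.2) by $2q^2$. So we may take $\Lambda+1=C_2q$, where $C_2$ depends only on $d$. The logarithm of the right side of (6.3) is then at most

$$-\frac32q^2+C_2q\Big(c_dp+\frac{dq^2}p\Big)+O(p)=q^2\Big(-\frac32+\frac{C_2c_d}\beta+C_2d\beta\Big)+O(p).$$

The $O(p)$ term depends on $T$ but not on $n$.

Choose $\beta=1/(2C_2d)$ and $c_d=\beta/(2C_2)$. The expression becomes $-\frac12\beta^2p^2+O(p)$, which tends to $-\infty$. Letting first $n\to\infty$ and then $p\to\infty$, we see that $\rho^n_t\to\nu_t$ for all $t\le T$. The sequence $\rho^n$ does not depend on $\nu$, so $\nu$ is unique. ∎

## 7. Proof of Corollary 2

**(a)** Along the particle system, $-\sum_{i\ne j}\log|x_i-x_j|$ is nonincreasing and $\sum_i|x_i|^2$ grows linearly. So the particles never collide, and the solution is global. Since $K$ is odd,

$$\frac d{dt}\langle\nu^n_t,\varphi\rangle=\frac1{n^2}\sum_{i\ne j}\nabla\varphi(x_i)\cdot K(x_i-x_j)=Q_\varphi(\nu^n_t,\nu^n_t).$$

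Thus $\nu^n$ is a weak solution, and Theorem 1 applies.

**(b)** We recall the definitions from [AGS, BCDP]. Let $\nu\in\mathcal P_2$ have finite energy. A field $\zeta\in L^2(\nu)$ belongs to $\partial\mathcal W(\nu)$ if

$$\mathcal W(\nu')-\mathcal W(\nu)\ge\inf_\Gamma\int\zeta(x)\cdot(y-x)\,d\Gamma+o(W_2(\nu,\nu')),$$

where $\Gamma$ ranges over the optimal plans from $\nu$ to $\nu'$. A gradient flow is a curve in $AC^2_{\rm loc}([0,\infty);\mathcal P_2)$ that solves the continuity equation with a velocity in $-\partial\mathcal W(\nu_t)$ for a.e. $t$.

*Every gradient flow from $\mu$ equals $\rho$.* Let $\varphi\in C_c^\infty$. For small $|\epsilon|$, the map $T_\epsilon=\mathrm{id}+\epsilon\nabla\varphi$ induces the unique optimal plan from $\nu$ to $(T_\epsilon)_\#\nu$. Also

$$\mathcal W((T_\epsilon)_\#\nu)-\mathcal W(\nu)=-\epsilon\,Q_\varphi(\nu,\nu)+O(\epsilon^2).$$

Using both signs of $\epsilon$, we find

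$$\int\zeta\cdot\nabla\varphi\,d\nu=-Q_\varphi(\nu,\nu)\qquad\text{for all }\zeta\in\partial\mathcal W(\nu).\tag{7.1}$$

So every gradient flow is a weak solution, and Theorem 1 applies.

*The curve $\rho$ is a gradient flow.* By the Frostman bound, (2.3) and (2.4), the field $v_t=K*\rho_t$ is bounded and $(1-\alpha)$-Hölder, uniformly in $t$. Since $\rho$ solves the continuity equation with this bounded velocity, it is a Lipschitz curve in $(\mathcal P_2,W_2)$.

Let $U=-\frac1{2\pi}\log|\cdot|*\rho_t$, so that $\nabla U=-v_t$. The logarithmic energy is nonnegative on signed measures of total mass zero for which it converges absolutely. This follows from the positive definiteness of Gaussians and the formula

$$-\log|z|=\int_0^\infty\big(e^{-\lambda|z|^2}-e^{-\lambda}\big)\frac{d\lambda}{2\lambda}.$$

Hence, for every $\nu'\in\mathcal P_2$ of finite energy and every optimal plan $\Gamma$ from $\rho_t$ to $\nu'$,

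$$\mathcal W(\nu')-\mathcal W(\rho_t)\ge\int U\,d(\nu'-\rho_t)\ge-\int v_t(x)\cdot(y-x)\,d\Gamma-CA\,W_2(\rho_t,\nu')^{2-\alpha}.$$

Therefore $-v_t\in\partial\mathcal W(\rho_t)$.

Finally, $v_t$ lies in the $L^2(\rho_t)$-closure of $\{\nabla\varphi:\varphi\in C_c^\infty\}$. By (7.1), $-v_t$ is thus the element of minimal norm in $\partial\mathcal W(\rho_t)$, as the definition in [BCDP] requires. ∎
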